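\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Stein's square function near the critical index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact order of growth of the $L^4(\R^2)$ norms of Stein's square function and of the maximal Bochner--Riesz operator as the index tends to its critical value. We also obtain a sharp H\"ormander condition for radial multipliers, and the sharp $L^4$ bound for maximal circular partial sums of double Fourier series.
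\end{abstract}

\maketitle

\section{Introduction}

We work in $\R^2$, with $\widehat f(\xi)=\int f(y)e^{-i\langle y,\xi\rangle}dy$. The operator with Fourier multiplier $m$ is denoted by $m(D)$, and its norm on $L^p$ by $\|m\|_{M_p}$. The Bochner--Riesz means $\cR^\alpha_t=(1-|D|^2/t^2)_+^\alpha$ give rise to a maximal operator and to Stein's square function \cite{Stein},
\[
\cR^\alpha_*f=\sup_{t>0}|\cR^\alpha_tf|,\qquad
G^\alpha f=\Big(\int_0^\infty|t\partial_t\cR^\alpha_tf|^2\frac{dt}t\Big)^{1/2}.
\]
Carbery \cite{Carbery} proved that $G^\alpha$ is bounded on $L^4$ for $\alpha>1/2$, and that $\cR^\alpha_*$ is bounded on $L^4$ for $\alpha>0$. It follows that a radial multiplier satisfying a H\"ormander condition with more than half a derivative in $L^2$ belongs to $M_p$ for $4/3\le p\le4$, see \cite{CGT}. Neither bound holds at the critical index. For $G^{1/2}$ this is elementary, and for $\cR^0_*$ it follows from Fefferman's theorem \cite{F71}. We ask how fast the norms blow up, and what survives at the critical index.

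The proofs of these results, and their refinements in \cite{Seeger,CS00}, treat the pieces of the multiplier at distance $2^{-j}$ from the circle one at a time. Each piece costs a power of $j$. This loss is real: for a nonnegative bump function $\chi\ne0$ and large $j$,
\begin{equation}\label{eq:bump}
\big\|\chi(2^j(1-|\cdot|^2))\big\|_{M_4}\approx j^{1/4}
\end{equation}
(see \cite{Cordoba}, and \cite[\S1]{CS26} for references on the lower bound). Adding the norms of the pieces therefore cannot give more than $O((2\alpha-1)^{-3/4})$ for $G^\alpha$ and $O(\alpha^{-5/4})$ for $\cR^\alpha_*$. For a fixed dilation, Carbery and Seeger \cite{CS26} recently proved the better bound $\|\cR^\alpha_1\|_{L^4\to L^4}\lc\alpha^{-1}$. They also showed that the disc multiplier mollified at scale $\delta$ has $M_4$ norm comparable to $\log\frac1\delta$.

We determine the order of growth for the square function and for the maximal operator. We do the same for the circular partial sums $S_rf(x)=\sum_{|k|\le r}\widehat f(k)e^{i\langle k,x\rangle}$ on $\T^2$, for which we put $S_N^*f=\sup_{r\le N}|S_rf|$.

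\begin{thm}\label{thm:main}
The following hold with absolute constants.

(i) $\|G^\alpha\|_{L^p\to L^p}\approx(2\alpha-1)^{-1/2}$ for $\frac12<\alpha\le1$ and $2\le p\le4$.

(ii) $\|\cR^\alpha_*\|_{L^4\to L^4}\approx\alpha^{-1}$ for $0<\alpha\le1$.

(iii) $\|S^*_N\|_{L^4(\T^2)\to L^4(\T^2)}\approx\log N$ for $N\ge2$.
\end{thm}

Thus $G^\alpha$ has comparable norms on $L^4$ and on $L^2$, uniformly in $\alpha$. The upper bounds are consequences of an inequality for imaginary powers. We call a function $\om:\R\to[0,\infty)$ \emph{admissible} if it is even and integrable and $(1+u)\om(u)$ is nonincreasing for $u\ge0$. Let
\[
g_\om f=\Big(\int_\R\big||D|^{iu}f\big|^2\om(u)\,du\Big)^{1/2}.
\]

\begin{thm}\label{thm:powers}
There is an absolute constant $C$ such that for all admissible $\om$ and $2\le p\le4$,
\begin{equation}\label{eq:powers}
\|g_\om f\|_p\le C\|\om\|_1^{1/2}\|f\|_p.
\end{equation}
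\end{thm}

The point is that one function cannot exhibit the loss in \eqref{eq:bump} for many values of $j$. For annuli accumulating at a single circle this is deduced in \cite{CS26} from their disjointness. In \eqref{eq:powers} all radii are present, and the annuli of each thickness cover the same set of frequencies. We replace disjointness by a monotonicity argument for pairs of lines (Lemma \ref{lem:lines}). Another closely related result is due to Lai and Liu \cite{LL}, who showed that averaging over logarithmically many scales removes the corresponding loss for point--line Schur multipliers on the Schatten class $S^4$.

Theorem \ref{thm:powers} also gives multiplier theorems with exactly half a derivative. Let $\widetilde m(u)=\int_0^\infty m(\rho)\rho^{-iu}\frac{d\rho}\rho$ be the Mellin transform. For a positive nondecreasing function $v$ on $[0,\infty)$ put
\[
\|m\|_v^2=\int_\R|\widetilde m(u)|^2(1+|u|)v(|u|)\,du,\qquad
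V=\int_\R\frac{du}{(1+|u|)v(|u|)}.
\]

\begin{cor}\label{cor:mult}
Suppose that $V<\infty$.

(i) For $m\in L^2(\frac{d\rho}\rho)$ and $2\le p\le4$,
\[
\big\|\sup_{t>0}|m(t|D|)f|\big\|_p\lc V^{1/2}\|m\|_v\|f\|_p.
\]

(ii) Let $0\ne\phi\in C_c^\infty(0,\infty)$. For $m\in L^2_{\rm loc}(0,\infty)$ and $\frac43\le p\le4$,
\[
\|m(|\cdot|)\|_{M_p}\lc_\phi V^{1/2}\sup_{t>0}\|\phi\,m(\cdot/t)\|_v.
\]
\end{cor}

\begin{remark}
For $v(u)=\log^\gamma(2+u)$ the hypothesis means $\gamma>1$. This cannot be relaxed, even for $p=2$. Indeed, let $\widetilde m\ge0$ be bounded and equal to $(|u|\log|u|\log\log|u|)^{-1}$ for large $|u|$. Then $\|m\|_v<\infty$ for $\gamma=1$, and so is the supremum in (ii). But $m$ is unbounded, since $\widetilde m$ is nonnegative and not integrable. On this scale the condition for $M_4$ is thus the same as the condition for $M_2$. Adding the norms of the dyadic pieces would require at least $\gamma>3/2$.
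\end{remark}

\subsubsection*{Notation}
We write $A\lc B$ if $A\le CB$, where $C$ depends only on fixed cutoff functions, and $A\approx B$ if also $B\lc A$. In proving upper bounds we assume, as we may by density, that $\widehat f\in C_c^\infty(\R^2\setminus\{0\})$.

\section{Lower bounds}\label{sec:lower}

Let $m\in L^1\cap L^2(\frac{d\rho}\rho)$. The Mellin transform of $t\mapsto m(t|D|)f(x)$ is $\widetilde m(u)|D|^{iu}f(x)$. Hence
\begin{equation}\label{eq:mellin}
\int_0^\infty|m(t|D|)f(x)|^2\frac{dt}t=\frac1{2\pi}\int_\R|\widetilde m(u)|^2\big||D|^{iu}f(x)\big|^2du.
\end{equation}
For $G^\alpha$ we have $m(\rho)=2\alpha\rho^2(1-\rho^2)_+^{\alpha-1}$ and $\widetilde m(u)=\alpha B(1-\frac{iu}2,\alpha)$. By Stirling's formula,
\begin{equation}\label{eq:Galpha}
G^\alpha f(x)\approx g_\om f(x),\qquad\om(u)=(1+|u|)^{-2\alpha},\quad\|\om\|_1=\frac2{2\alpha-1},
\end{equation}
uniformly for $\frac12<\alpha\le1$. Now let $f_\eps(x)=e^{ix_1}f_0(\eps x)$, where $0\ne\widehat{f_0}\in C_c^\infty$. As $\eps\to0$ we have $\big||D|^{iu}f_\eps(x/\eps)\big|\to|f_0(x)|$ for all $u$ and $x$. By Fatou's lemma the norm of $g_\om$ on $L^p$ is at least $\|\om\|_1^{1/2}$. This is the lower bound in part (i) of Theorem \ref{thm:main}.

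For parts (ii) and (iii) we use a version of the radial examples of Kenig and Tomas \cite{KTweak} and of \cite[\S2]{CS26}.

\begin{lem}\label{lem:lower}
Let $0<\eps\le\frac14$. Let $m\ge0$ be bounded and supported in the unit disc, with $m(\xi)\ge c$ for $\frac12\le|\xi|\le1-\eps$. Then $\|m\|_{M_4}\gc c\log\frac1\eps$.
\end{lem}

\begin{proof}
Choose a real $\chi\in C_c^\infty(\frac14,2)$ equal to $1$ on $[\frac12,1]$. With $\sigma=1-|\xi|$, define $f_1$ and $f_2$ by
\begin{align*}
\widehat{f_1}(\xi)&=\chi(|\xi|)\frac{\sigma}{\sigma^2+\eps^2}=\chi(|\xi|)\int_0^\infty e^{-\eps s}\sin(s\sigma)\,ds,\\
\widehat{f_2}(\xi)&=\chi(|\xi|)\log\frac{1+\sigma^2}{\eps^2+\sigma^2}=2\chi(|\xi|)\int_0^\infty\frac{e^{-\eps s}-e^{-s}}s\cos(s\sigma)\,ds.
\end{align*}
By the asymptotics of the Bessel function $J_0$ and integration by parts, the kernel of $\chi(|D|)e^{\pm is|D|}$ is $O((1+|x|)^{-1/2}(1+||x|-s|)^{-4})$ for $s\ge0$. Consequently
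\[
|f_1(x)|\lc\frac{(1+|x|)^{-1/2}}{1+\eps|x|},\qquad|f_2(x)|\lc\frac{(1+|x|)^{-3/2}}{1+\eps|x|},
\]
and $\|f_1\|_4\|f_2\|_{4/3}\lc\log\frac1\eps$. On the other hand $m\widehat{f_1}\widehat{f_2}\ge0$, so that
\[
\langle m(D)f_1,f_2\rangle\gc c\int_\eps^{1/2}\log\frac1\sigma\,\frac{d\sigma}\sigma\gc c\log^2\frac1\eps.\qedhere
\]
\end{proof}

For $\alpha\le\frac12$ the lemma applies to $(1-|\xi|^2)_+^\alpha$ with $\eps=e^{-1/\alpha}$ and $c=1/e$. This gives the lower bound in (ii), which is trivial for $\alpha>\frac12$.

For (iii), fix a nonnegative $\eta\in C_c^\infty(0,1)$ with integral one, and let
\begin{equation}\label{eq:hdelta}
h_\delta(\rho)=\int\one_{[0,e^{-\delta s}]}(\rho)\,\eta(s)\,ds,\qquad0<\delta\le1.
\end{equation}
Then $h_\delta=1$ on $[0,e^{-\delta}]$ and $h_\delta=0$ on $[1,\infty)$. We may assume that $N$ is large. Put $\delta=N^{-1/3}$ and let $K$ be the kernel of $h_\delta(|D|/N)$. On periodic functions, convolution with $K$ is an average of the operators $S_r$ with $r\le N$. Three integrations by parts give $\int_{|x|>1}|K|\lc\delta^{-3}N^{-1}=1$. For a kernel supported in $\{|x|\le1\}$, the norm on $L^4(\R^2)$ is at most a constant times the norm on $L^4(\T^2)$, as one sees by cutting the function into pieces supported in unit squares. Lemma \ref{lem:lower} now yields
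\[
\log N\lc\|h_\delta(|\cdot|)\|_{M_4}\lc1+\|S_N^*\|_{L^4(\T^2)\to L^4(\T^2)}.
\]

\section{Upper bounds}

\subsection{Consequences of Theorem \ref{thm:powers}}
The upper bound in part (i) of Theorem \ref{thm:main} is immediate from \eqref{eq:Galpha}. For maximal operators we use Mellin inversion, as in \cite{CM}. Together with the Cauchy--Schwarz inequality it gives
\begin{equation}\label{eq:sup}
\sup_{t>0}|m(t|D|)f|\le\frac1{2\pi}\Big(\int\frac{|\widetilde m(u)|^2}{\om(u)}du\Big)^{1/2}g_\om f.
\end{equation}
In particular, if $|\widetilde m|\le\om$ with $\om$ admissible, then this maximal operator has norm $O(\|\om\|_1)$ on $L^4$.

The Mellin transform of $(1-\rho^2)_+^\alpha-e^{-\rho^2}$ is
\[
\frac12\Gamma\Big(-\frac{iu}2\Big)\Big(\frac{\Gamma(1+\alpha)}{\Gamma(1+\alpha-\frac{iu}2)}-1\Big)=O\big((1+|u|)^{-1-\alpha}\big),
\]
uniformly for $0<\alpha\le1$. The Gaussian term is controlled by the Hardy--Littlewood maximal function. This proves part (ii) of Theorem \ref{thm:main}.

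In the same way, the Mellin transform of $h_\delta-h_1$ is
\[
\int\frac{e^{isu}-e^{i\delta su}}{iu}\,\eta(s)\,ds=O\big((1+|u|)^{-1}(1+\delta|u|)^{-1}\big).
\]
Hence $\sup_t|h_\delta(t|D|)f|$ has $L^4$ norm $O(\log\frac2\delta)\|f\|_4$. For a bounded continuous multiplier, an $L^p(\R^2)$ bound for the maximal operator over dilations implies the same bound on $L^p(\T^2)$, see \cite{KTtransf}. We take $\delta=(2N)^{-2}$. Then $h_\delta(|k|/\sqrt{n+1})=\one_{\{|k|^2\le n\}}$ for all $k\in\Z^2$ and all integers $0\le n\le N^2$. This proves part (iii).

For Corollary \ref{cor:mult} let $\om(u)=((1+|u|)v(|u|))^{-1}$. Part (i) follows from \eqref{eq:sup}. For part (ii) put $m_t=\phi\,m(\cdot/t)$, $A=\sup_t\|m_t\|_v$ and $f_t=\phi(t|D|)f$. Then
\[
|\phi^2(t|D|)m(|D|)f|=|m_t(t|D|)f_t|\le A\,g_\om f_t.
\]
By Gaussian randomization, \eqref{eq:powers} extends to functions with values in a Hilbert space. Two applications of Littlewood--Paley theory give
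\begin{align*}
\|m(|D|)f\|_4&\lc A\Big\|\Big(\int_0^\infty(g_\om f_t)^2\frac{dt}t\Big)^{1/2}\Big\|_4\\
&\lc AV^{1/2}\Big\|\Big(\int_0^\infty|f_t|^2\frac{dt}t\Big)^{1/2}\Big\|_4\lc AV^{1/2}\|f\|_4.
\end{align*}
Duality and interpolation give the other exponents.

\subsection{Proof of Theorem \ref{thm:powers}}
The case $p=2$ is Plancherel's theorem, so it suffices to treat $p=4$. Fix a nonnegative $\psi\in C_c^\infty(-1,1)$, not identically zero, and let $\la_0=10^4$. For $R\ge2\la_0$ define
\[
\Gamma_tf=\int_{\la_0}^R|\psi(t|D|-\la)f|^2\,d\la.
\]
As in \cite{CS26}, the main step is a bound for a sum of fourth powers over the scales.

\begin{prop}\label{prop:main}
For $R\ge2\la_0$,
\[
\int_1^R\|\Gamma_tf\|_2^2\,\frac{dt}t\lc\log R\;\|f\|_4^4.
\]
\end{prop}

We shall repeatedly use the following standard localized form of Plancherel's theorem.

\begin{lem}\label{lem:planch}
Let $\ell_1,\ell_2$ be independent real linear forms on $\R^2$. Put $w=(1+\ell_1^2+\ell_2^2)^{-2}$ and $\mathsf D_j=\ell_j(\nabla_\xi)$. Let $m$ be a $C^2$ function whose values are operators between two Hilbert spaces, and suppose that $\|\mathsf D_1^i\mathsf D_2^jm\|\le A$ for $i+j\le2$. Then
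\[
|m(D)g|^2*w\lc A^2\,|g|^2*w\quad\text{pointwise}.
\]
\end{lem}

\begin{proof}
By a translation and a linear change of variables, it suffices to prove this at the origin with $\ell_j(x)=x_j$. Then $\int|g|^2w$ is a multiple of $\|\widehat g\|_{H^{-2}}^2$. Multiplication by $m^*$ has norm $O(A)$ on $H^2$ by the Leibniz rule, and the claim follows by duality.
\end{proof}

Assume Proposition \ref{prop:main} for the moment. We first show that
\begin{equation}\label{eq:allt}
\Big\|\int_0^\infty\Gamma_tf\,\frac{dt}t\Big\|_2\lc\log R\;\|f\|_4^2.
\end{equation}
Let $\Phi_k=\int_{R^k}^{R^{k+1}}\Gamma_tf\,\frac{dt}t$ for $k\in\Z$. Choose $\beta\in C_c^\infty$ supported in $\{|\xi|\le4\}$ and equal to $1$ on $\{|\xi|\le2\}$, and put $f_k=(\beta(R^{k-1}D)-\beta(R^{k+2}D))f$. Only the frequencies $R^{-k-1}\le|\xi|\le2R^{1-k}$ of $f$ enter $\Phi_k$, so $\Phi_k$ is unchanged when $f$ is replaced by $f_k$. By Mikhlin's theorem,
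\begin{equation}\label{eq:LP}
\sum_k\|f_k\|_4^4\le\Big\|\sum_k|f_k|^2\Big\|_2^2\lc\|f\|_4^4,
\end{equation}
uniformly in $R$.

Let $\Phi_k^0=\beta(R^{k+1}D)\Phi_k$. The spectrum of $\Phi_k-\Phi_k^0$ lies in the annulus $\{2R^{-k-1}\le|\xi|\le4R^{1-k}\}$, and these annuli have bounded overlap. The Cauchy--Schwarz inequality in $t$ and a dilated form of Proposition \ref{prop:main} therefore give
\[
\Big\|\sum_k(\Phi_k-\Phi_k^0)\Big\|_2^2\lc\sum_k\|\Phi_k\|_2^2\lc\log^2R\sum_k\|f_k\|_4^4.
\]
Next let $w_k(x)=R^{-2k-2}(1+|R^{-k-1}x|^2)^{-2}$. We apply Lemma \ref{lem:planch}, with $\ell_j(x)=R^{-k-1}x_j$, to $\xi\mapsto\psi(t|\xi|-\la)$, viewed as a function with values in $L^2([\la_0,R]\times[R^k,R^{k+1}],d\la\frac{dt}t)$. Here $A^2\lc\log R$, and so
\[
|\Phi_k^0|\lc\Phi_k*w_k\lc\log R\;|f_k|^2*w_k.
\]
By duality and the Hardy--Littlewood maximal theorem,
\[
\Big\|\sum_k|f_k|^2*w_k\Big\|_2\lc\Big\|\sum_k|f_k|^2\Big\|_2.
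\]
In view of \eqref{eq:LP}, this proves \eqref{eq:allt}.

Now we apply \eqref{eq:mellin} to $m=\psi(\cdot-\la)$. If $|u|\le\la/2$, then $|u\log(\rho/\la)|\le1$ on the support of $m$, and hence $|\widetilde m(u)|\gc1/\la$. For $|u|\le R/4$ we integrate this over $\la_u\le\la\le2\la_u$, where $\la_u=\max(\la_0,2|u|)$. The result is
\[
\int_{|u|\le R/4}\big||D|^{iu}f\big|^2\frac{du}{1+|u|}\lc\int_0^\infty\Gamma_tf\,\frac{dt}t.
\]
Thus \eqref{eq:allt} implies \eqref{eq:powers} for $\om_r(u)=(1+|u|)^{-1}\one_{[-r,r]}(u)$ when $r\ge\la_0$. For $r<\la_0$ the same inequality follows from Mikhlin's theorem and Minkowski's inequality. Finally, an admissible $\om$ agrees almost everywhere with $\int\om_r\,d\mu(r)$ for some positive measure $\mu$. Therefore
\[
\|(g_\om f)^2\|_2\le\int\|(g_{\om_r}f)^2\|_2\,d\mu(r)\lc\|f\|_4^2\int\|\om_r\|_1\,d\mu(r)=\|\om\|_1\|f\|_4^2.
\]
It remains to prove Proposition \ref{prop:main}.

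\subsection{An inequality for pairs of lines}
We regard $P=(x,\theta)\in\R^2\times[-1,1]$ as the point $x$ together with the line through $x$ in the direction $(\theta,1)$. The quantity
\[
d(P,P')=|x_1-x_1'-\theta(x_2-x_2')|+|x_1-x_1'-\theta'(x_2-x_2')|
\]
is small when each of the two points is close to the line of the other.

\begin{lem}\label{lem:lines}
Let $F\ge0$ be integrable on $\R^2\times[-1,1]$, and put $\varrho(x)=\int F(x,\theta)\,d\theta$. Then for every $h>0$,
\[
\iint_{d(P,P')\le h}|\theta-\theta'|\,F(P)F(P')\,dP\,dP'\lc h^2\|\varrho\|_2^2.
\]
\end{lem}

No logarithm appears here, although $|\theta-\theta'|$ ranges over all scales. We differentiate a Gaussian form with respect to a scale parameter and discard a positive definite term. Telescoping arguments of this kind have been used for entangled multilinear forms by Kova\v c \cite{Kovac} and Durcik \cite{Durcik}.

\begin{proof}
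By a dilation in $x$ we may take $h=1$. Put
\[
y=x_2-x_2',\qquad\tau=\theta-\theta',\qquad z=x_1-x_1'-\tfrac12(\theta+\theta')y.
\]
Then $d(P,P')=|z-\frac12\tau y|+|z+\frac12\tau y|$. So $d(P,P')\le1$ implies $|z|\le1$ and $|\tau y|\le1$.

Let $q$ be the convolution of $e^{-|z|}$ and $(\sin z/z)^2$. It is smooth and even, and $0<q(z)\lc(1+z^2)^{-1}$. Its Fourier transform is nonnegative and supported in $[-2,2]$. Moreover
\begin{equation}\label{eq:q}
q''(z)=q(z)-2(\sin z/z)^2\le q(z).
\end{equation}
For $L>0$ define
\[
K_L(P,P')=L^{-1}e^{-y^2/L^2-L^2\tau^2}q(z),\qquad E(L)=\iint K_L(P,P')F(P)F(P')\,dP\,dP'.
\]

We claim that $K_L$ is a positive definite kernel. Let $\zeta=x_2/L+iL\theta$ and $s=x_1-\frac12\theta x_2$, and define $\zeta'$, $s'$ in the same way from $P'$. Then $z=s-s'+\frac12\operatorname{Im}(\zeta\overline{\zeta'})$. Hence, for real $b$,
\[
e^{-|\zeta-\zeta'|^2}e^{ibz}
=e^{-|\zeta|^2+ibs}\,e^{-|\zeta'|^2-ibs'}\exp\Big((1+\tfrac b4)\zeta\overline{\zeta'}+(1-\tfrac b4)\overline\zeta\zeta'\Big).
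\]
Expanding the last factor in a power series shows that this kernel is positive definite for $|b|\le4$. Integration against $\widehat q(b)$ proves the claim.

Let $X=\partial_{x_2}+\theta\partial_{x_1}$ act on $P$, and let $X'$ be the same vector field acting on $P'$. The kernel $XX'K_L$ is positive definite too, since it is a limit of difference quotients of $K_L$ taken in the same way in both variables. On functions of $(y,\tau,z)$ we have $X=\partial_y+\frac\tau2\partial_z$ and $X'=-\partial_y+\frac\tau2\partial_z$. Thus $XX'=-\partial_y^2+\frac{\tau^2}4\partial_z^2$. A direct computation and \eqref{eq:q} give
\begin{align*}
-L\partial_LK_L&=2L^2\tau^2K_L-\tfrac12L^2\partial_y^2K_L\\
&=\tfrac12L^2XX'K_L+L^2\tau^2\big(2K_L-\tfrac18\partial_z^2K_L\big)\\
&\ge\tfrac12L^2XX'K_L+L^2\tau^2K_L.
\end{align*}
All these kernels are continuous and bounded, locally uniformly in $L$. We integrate against $F(P)F(P')$ and drop the positive definite term, obtaining
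\[
-E'(L)\ge\iint\tau^2e^{-y^2/L^2-L^2\tau^2}q(z)\,F(P)F(P')\,dP\,dP'.
\]
If $0<|\tau|\le2$ and $|\tau y|\le1$, the interval $1/|\tau|\le L\le2/|\tau|$ shows that
\[
\int_{1/2}^\infty\tau^2e^{-y^2/L^2-L^2\tau^2}\,dL\ge e^{-5}|\tau|.
\]
Since $E\ge0$, the left side of the asserted inequality is therefore $O(E(\frac12))$. Finally,
\[
K_{1/2}(P,P')\lc e^{-(x_2-x_2')^2}\big(1+(x_1-x_1')^2\big)^{-1}
\]
because $|\theta|,|\theta'|\le1$. Young's inequality gives $E(\frac12)\lc\|\varrho\|_2^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
By a smooth conical partition of unity and rotation invariance, we may assume that $\widehat f$ is supported in $\{|\xi_1|\le\xi_2/10\}$. We write $\theta(\xi)=\xi_1/\xi_2$.

We shall use the following form of Bernstein's inequality. If $\widehat g$ is supported in a parallelogram, then $|g|^2\lc|g|^2*w$, where $w$ is an $L^1$-normalized weight adapted to the dual parallelogram, with any fixed rate of polynomial decay.

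We begin by defining the functions to which Lemma \ref{lem:lines} will be applied. Choose a real $\varphi\in C_c^\infty((-1,1)^2)$ with $\sum_{n\in\Z^2}\varphi(\xi-n)^2=1$, and put $f_{h,n}=\varphi(hD-n)f$ for $h>0$. Bernstein's inequality and Lemma \ref{lem:planch} give
\begin{equation}\label{eq:carleson}
\sum_n|f_{h,n}|^2\lc|f|^2*h^{-2}(1+|\cdot/h|^2)^{-2}.
\end{equation}
This is the familiar bound, going back to Carleson, for equally spaced square functions. Let $\cN$ be the set of $n\in\Z^2$ with $n_2\ge2$ and $|n_1|\le n_2/2$. For $n\in\cN$ let $J_n\subset[-1,1]$ be the interval with center $n_1/n_2$ and length $1/n_2$. Define
\[
F_h(x,\theta)=\sum_{n\in\cN}|f_{h,n}(x)|^2\,\frac{\one_{J_n}(\theta)}{|J_n|}.
\]
By \eqref{eq:carleson}, $\|\int F_h\,d\theta\|_2\lc\|f\|_4^2$. For $a\in2^\Z$ let
\[
B_a(h)=\frac a{h^2}\iint_{\frac a{32}\le|\theta-\theta'|\le112a}\Big(1+\frac{d(P,P')}h\Big)^{-4}F_h(P)F_h(P')\,dP\,dP'.
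\]
We apply Lemma \ref{lem:lines} to $F_h$ at the scales $2^kh$, $k\ge0$. This gives
\begin{equation}\label{eq:suma}
\sum_{a\in2^\Z}B_a(h)\lc\sum_{k\ge0}2^{-4k}2^{2k}\|f\|_4^4\lc\|f\|_4^4\qquad\text{for every }h>0.
\end{equation}
We shall prove that
\begin{equation}\label{eq:claim}
\|\Gamma_tf\|_2^2\lc\sum_{\substack{a\in2^\Z\\R^{-1/2}\le a\le1}}B_a(at).
\end{equation}
The proposition then follows from the substitution $h=at$ and \eqref{eq:suma}:
\[
\int_1^R\|\Gamma_tf\|_2^2\frac{dt}t\lc\int_{R^{-1/2}}^R\sum_aB_a(h)\,\frac{dh}h\lc\log R\;\|f\|_4^4.
\]
Both sides of \eqref{eq:claim} behave in the same way under dilations, so we take $t=1$. We use Fefferman's biorthogonality argument \cite{F73} for two circles, as in \cite{Carbery}. Then we sort the pairs of caps by their angle, as in \cite{Seeger,CS00,CS26}.

\subsubsection{Biorthogonality}
Let $\vartheta\in C_c^\infty(-1,1)$ satisfy $\sum_{\nu\in\Z}\vartheta(s-\nu)=1$. A \emph{cap} is a pair $\ka=(\la,\nu)\in[\la_0,R]\times\Z$ for which $\theta_\ka=\nu\la^{-1/2}$ satisfies $|\theta_\ka|\le\frac15$. We write $d\ka$ for the product of $d\la$ and counting measure. Put
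\[
m_\ka(\xi)=\psi(|\xi|-\la)\,\vartheta(\la^{1/2}\theta(\xi)-\nu)\,\one_{\{\xi_2>0\}},\qquad g_\ka=m_\ka(D)f.
\]
Then $\psi(|D|-\la)f=\sum_\nu g_{(\la,\nu)}$.

Fix $\la'\le\la$. Suppose that $\xi+\xi'=\zeta$, where $\xi$ and $\xi'$ lie in the supports of $m_{(\la,\nu)}$ and $m_{(\la',\nu')}$. Then $|\zeta|\approx\la$, and the angle $\gamma$ between $\xi'$ and $\zeta$ satisfies
\[
|\xi|^2=(|\zeta|-|\xi'|)^2+4|\zeta||\xi'|\sin^2(\gamma/2).
\]
So $\zeta$, $\la$ and $\la'$ determine $\sin^2(\gamma/2)$ up to an error $O(1/\la')$. This confines $\xi'$, and hence also $\xi$, to two discs of radius $O(\sqrt{\la'})$. Each $\zeta$ thus arises from $O(1)$ pairs $(\nu,\nu')$. By Plancherel's theorem,
\begin{equation}\label{eq:biorth}
\|\Gamma_1f\|_2^2=\iint\Big\|\sum_{\nu,\nu'}g_{(\la,\nu)}g_{(\la',\nu')}\Big\|_2^2d\la\,d\la'\lc\iint\|g_\ka g_{\ka'}\|_2^2\,d\ka\,d\ka'.
\end{equation}

\subsubsection{Sorting the pairs of caps}
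The \emph{scale} of $(\ka,\ka')$ is the least $a\in2^\Z$ with
\[
a\ge\max\big(\la^{-1/2},\la'^{-1/2},|\theta_\ka-\theta_{\ka'}|/100\big).
\]
It lies in $[R^{-1/2},1]$. Fix $a$ in this range. We shall show that the pairs of scale $a$ contribute $O(B_a(a))$ to \eqref{eq:biorth}, which proves \eqref{eq:claim}.

For $i\in\Z$ we divide the caps with $\la\ge a^{-2}$ and $ia\le\theta_\ka<(i+1)a$ into two \emph{classes of index $i$}. The \emph{low} class consists of those with $\la<4a^{-2}$, and the other class of the rest. Two classes of indices $i$ and $i'$ are \emph{related} if $|i-i'|\le101$ and, in addition, either $|i-i'|\ge49$ or at least one of them is low. By the minimality of the scale, every pair of scale $a$ lies in $\cK\times\cK'$ for related classes $\cK$ and $\cK'$.

Fix such classes, and put
\[
\ell_1(x)=a^{-1}(x_1-iax_2),\qquad\ell_2(x)=x_2,\qquad W_i=(1+\ell_1^2+\ell_2^2)^{-2}.
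\]
Let $\langle x\rangle_\ka=1+|x_2|+\la^{1/2}|x_1-\theta_\ka x_2|$ and $w_\ka=\la^{1/2}\langle\cdot\rangle_\ka^{-8}$. On the support of $m_\ka$ the quantity $\xi_1$ varies by $O(\la^{1/2})$, and $\theta_\ka\xi_1+\xi_2$ varies by $O(1)$. Hence $|g_\ka|^2\lc|g_\ka|^2*w_\ka$.

Let $(\ka,\ka')\in\cK\times\cK'$ have scale $a$. For all $x,y\in\R^2$ we have $1+|\ell_1(x)|+|\ell_2(x)|\lc\langle y\rangle_\ka\langle x-y\rangle_{\ka'}$. Also
\[
(\la\la')^{1/2}\int\langle y\rangle_\ka^{-4}\langle x-y\rangle_{\ka'}^{-4}\,dy\lc\min\big(\la^{1/2},\la'^{1/2},|\theta_\ka-\theta_{\ka'}|^{-1}\big)\lc a^{-1}.
\]
The first two bounds in the minimum come from dropping one factor of the integrand. The third comes from using $y_1-\theta_\ka y_2$ and $y_1-\theta_{\ka'}y_2$ as coordinates. It follows that $w_\ka*w_{\ka'}\lc a^{-1}W_i$. With $A_\cK=\int_\cK|g_\ka|^2d\ka$, the pairs of scale $a$ in $\cK\times\cK'$ thus contribute to \eqref{eq:biorth} at most a constant times
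\begin{equation}\label{eq:class}
a^{-1}\iint A_\cK(x)A_{\cK'}(x')W_i(x-x')\,dx\,dx'.
\end{equation}

\subsubsection{Passing from caps to squares}
Let $\cN(\cK)$ be the set of $n\in\Z^2$ for which the support of $\varphi(a\cdot-n)$ meets that of some $m_\ka$ with $\ka\in\cK$. Then
\[
g_\ka=m_\ka(D)\sum_{n\in\cN(\cK)}\varphi(aD-n)f_{a,n},\qquad\ka\in\cK.
\]
We view this as a multiplier with values in the operators from $\ell^2(\cN(\cK))$ to $L^2(\cK,d\ka)$. The derivatives in Lemma \ref{lem:planch} are
\[
\mathsf D_1=a^{-1}(\partial_{\xi_1}-ia\,\partial_{\xi_2}),\qquad\mathsf D_2=\partial_{\xi_2}.
\]
For $\ka\in\cK\cup\cK'$ we have $|\theta(\xi)-ia|\lc a$ and $|\xi|\approx\la\ge a^{-2}$ on the support of $m_\ka$. There $\mathsf D_1|\xi|=(\xi_1-ia\xi_2)/(a|\xi|)$ and $\mathsf D_2|\xi|$ are $O(1)$, and the second derivatives of $|\xi|$ are $O(a^{-2}\la^{-1})$. The first and second derivatives of $\la^{1/2}\theta(\xi)$ are $O(a^{-1}\la^{-1/2})$ and $O(a^{-2}\la^{-3/2})$. Consequently all derivatives of $m_\ka$ of order at most two with respect to $\mathsf D_1,\mathsf D_2$ are bounded. The same holds for $\varphi(a\cdot-n)$. For each $\xi$, the caps $\ka$ with $\xi\in\operatorname{supp}m_\ka$ form a set of measure $O(1)$, and only $O(1)$ values of $n$ occur. Lemma \ref{lem:planch} therefore gives
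\[
A_\cK*W_i\lc\sum_{n\in\cN(\cK)}|f_{a,n}|^2*W_i,
\]
and the same inequality for $\cK'$ with the same weight $W_i$. Applying these in turn, we bound \eqref{eq:class} by a constant times
\begin{equation}\label{eq:squares}
a^{-1}\sum_{n\in\cN(\cK)}\sum_{n'\in\cN(\cK')}\iint|f_{a,n}(x)|^2|f_{a,n'}(x')|^2W_i(x-x')\,dx\,dx'.
\end{equation}

It remains to locate the intervals $J_n$. Let $n\in\cN(\cK)$. Choose $\ka\in\cK$ and $\xi\in\operatorname{supp}m_\ka$ with $|n-a\xi|_\infty\le1$. We have $|\theta(\xi)|\le\frac14$ and $a\la\ge\la^{1/2}\ge100$. Hence
\[
\frac{a\la}2\le n_2\le2a\la,\qquad\Big|\frac{n_1}{n_2}-\theta(\xi)\Big|\le\frac5{2a\la},
\]
and in particular $n\in\cN$. Since $(a\la)^{-1}\le a$ and $|\theta(\xi)-\theta_\ka|\le a$, we obtain
\begin{equation}\label{eq:Jn}
J_n\subset[(i-5)a,(i+6)a],\qquad\text{and}\quad|J_n|\ge a/8\ \text{ if $\cK$ is low.}
\end{equation}
The corresponding statements hold for $\cK'$. As the two classes are related, it follows that
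\[
a/32\le|\theta-\theta'|\le112a
\]
on at least half of the rectangle $J_n\times J_{n'}$. On the whole rectangle, $\theta$ and $\theta'$ are within $O(a)$ of $ia$, and so
\[
W_i(x-x')\lc\big(1+d(P,P')/a\big)^{-4}.
\]
Each term of \eqref{eq:squares} is therefore bounded by a constant times the contribution of $(n,n')$ to $B_a(a)$. By \eqref{eq:Jn}, each $n$ belongs to $\cN(\cK)$ for only $O(1)$ classes $\cK$. Summing \eqref{eq:squares} over all pairs of related classes thus gives $O(B_a(a))$. This proves \eqref{eq:claim} and Proposition \ref{prop:main}. \qed

\section{Concluding remarks}

\subsection{The monotonicity assumption}
In Theorem \ref{thm:powers} it is not enough to assume that $\om(u)$ itself is nonincreasing in $|u|$. The Mellin transform of the profile in \eqref{eq:bump} is $O(2^{-j}(1+2^{-j}|u|)^{-2})$. If \eqref{eq:powers} held uniformly for these weights, then \eqref{eq:sup} would contradict \eqref{eq:bump}.

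\subsection{Other exponents and higher dimensions}
The upper bounds in parts (ii) and (iii) of Theorem \ref{thm:main} hold for $2\le p\le4$ with the same proof, but we have shown them to be sharp only for $p=4$. In particular, we do not settle whether the circular partial sums of an $L^2$ function converge almost everywhere. Our argument also depends on the planar inequality \eqref{eq:biorth}, and it does not give the analogue of Theorem \ref{thm:powers} in $\R^d$ at $p=\frac{2d}{d-1}$ for $d\ge3$.

\end{document}
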